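\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\st}{\operatorname{st}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{theor}{Theorem}
\newtheorem*{propo}{Proposition}

\title{Topological manifolds above smooth Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
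Let $k$ be an algebraically closed, non-trivially valued non-Archimedean field of residue characteristic zero which has a countable dense subset, and let $X$ be a $k$-analytic space. Letting seminorms take their values in Viro's complex tropical hyperfield, one obtains a topological space $X^\varphi$ above $X$. We prove that $X^\varphi$ is a topological manifold of dimension $2n$ when $X$ is smooth of dimension $n$, that smooth proper morphisms become fibre bundles, and that for a smooth proper variety one recovers the manifold of complex points up to homeomorphism. The \'etale cohomology with compact support of any locally closed subset of $X$ is the ordinary cohomology with compact support of its preimage. The hardest case is that of the affine space. It rests on a notion of convexity on the line and on a theorem of Hamstrom and Dyer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

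Let $k$ be an algebraically closed non-Archimedean field and $X$ a $k$-analytic space. Every locally closed subset $S\subset X$ has \'etale cohomology groups with compact support \cite{Ber93}. F.~Martin \cite{Mar} proved that for semi-algebraic $S$ they are finite and satisfy the K\"unneth formula, as the cohomology of a complex semi-algebraic set does. E.~Hrushovski and F.~Loeser \cite{HL} used this over $\C((t))$ to study the Milnor fibration. These groups are not, however, the cohomology of the topological space $S$. A smooth Berkovich space does not look like a manifold either: the projective line is a tree with a dense set of branch points.

We show that in residue characteristic zero both defects have the same cause. A point of $X$ remembers the modulus of a function and forgets its argument. Once the argument is restored, one gets a manifold whose topology computes \'etale cohomology.

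Following O.~Viro \cite{Viro}, define a multivalued addition on $\C$ by
\[
a\boxplus b=b\boxplus a=
\begin{cases}
\{a\} & \text{if } |a|>|b|,\\
\text{the shorter closed arc from $a$ to $b$ on } \{|z|=|a|\} & \text{if } |a|=|b|,\ b\neq -a,\\
\{z : |z|\leq |a|\} & \text{if } b=-a.
\end{cases}
\]
A \emph{phase} on a ring is a multiplicative map $\psi$ to $\C$ such that $\psi(f+g)\in\psi(f)\boxplus\psi(g)$, suitably normalized (definition \ref{defphase}). Its modulus is an ultrametric seminorm. We write $[z]=z/|z|$ for $z\in\C^\times$, and $[0]=0$. A phase $\varphi$ on $k$ whose modulus is the norm of $k$ is \emph{standard} if $\varphi(u)=[\iota(\tilde u)]$ whenever $|u|=1$, for some embedding $\iota:\tilde k\to\C$. Every embedding arises in this way. We set
\[
X^\varphi=\{(x,\psi) : x\in X,\ \psi \text{ a phase on } \Hh(x) \text{ extending } \varphi,\ |\psi|=|\cdot|_x\},
\]
with the topology of pointwise convergence. This space is functorial in $X$, it involves no choice of model, and it maps properly to $X$. We write $S^\varphi$ for the preimage of a subset $S$. We call $k$ \emph{separable} if it has a countable dense subset; then $\tilde k$ is countable.

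\begin{theor}\textbf{\ref{main}.}
Let $k$ be algebraically closed, non-trivially valued, separable and of residue characteristic zero. Let $\varphi$ be a standard phase on $k$, and $X$ a Hausdorff $k$-analytic space.
\begin{enumerate}
\item If $X$ is smooth of pure dimension $n$, then $X^\varphi$ is a topological manifold of dimension $2n$. If moreover $Y\to X$ is smooth and proper, then $Y^\varphi\to X^\varphi$ is a locally trivial fibration.
\item If $X=\X^{an}$ for a smooth proper $k$-scheme $\X$, then $X^\varphi$ is homeomorphic to $(\X\otimes_{k,\sigma}\C)(\C)$, for every embedding $\sigma:k\to\C$ which agrees with $\iota$ on $\overline\Q$.
\item For every locally closed $S\subset X$ and every finite abelian group $\Lambda$, there are canonical isomorphisms
\[
H^q_c((X,S)_{\text{\'et}},\Lambda)\simeq H^q_c(S^\varphi,\Lambda).
\]
Finite \'etale covers of $X$ are equivalent to finite covering spaces of $X^\varphi$.
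\end{enumerate}
\end{theor}

Thus a connected smooth proper analytic space, algebraic or not, is canonically the quotient of a closed manifold of twice its dimension. Its automorphisms act on this manifold by homeomorphisms, and its \'etale fundamental group is the profinite completion of the fundamental group of the manifold. Assertion (3) holds without separability, so it applies to the groups of \cite{Mar} over $\C((t))$.

\'Etale morphisms give local homeomorphisms, so the heart of (1) is the following statement.

\begin{propo}\textbf{\ref{affine}} (special case)\textbf{.}
The space $(\Aff^{n,an}_k)^\varphi$ is homeomorphic to $\R^{2n}$.
\end{propo}

To prove it we introduce convex subsets of the line and show that they are acyclic. This first gives that the projective line becomes a $2$-sphere. It then gives that these spheres are uniformly locally connected in families, which allows an induction on $n$. In section \ref{milnor} we apply the same methods to degenerations and to the analytic Milnor fibre.

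Let us describe the closest earlier work. Over a discretely valued field with residue field in $\C$, P.~Achinger and M.~Talpo \cite{AT} attach a \emph{homotopy type} to a smooth rigid space, and V.~Berkovich \cite{Ber15} constructs integral cohomology groups. Both use the spaces of Kato and Nakayama \cite{KN} attached to formal models. There is also the motivic Betti realization of J.~Ayoub \cite{Ay}, and finiteness theorems for tame fundamental groups are proved in \cite{AHLS}. What is new here is an actual space, which is a manifold and on which morphisms act by actual maps.

Points with values in a hyperfield were studied by J.~Jun \cite{Jun}; see \cite{JSY} for signs and \cite{CVY} for power classes. In the spirit of S.~Payne's theorem \cite{Payne}, one can think of $X^\varphi$ as the limit of all the phase tropicalizations of G.~Mikhalkin \cite{Mik}. Viro suggested that non-singular phase tropical varieties are manifolds, and this was proved for non-singular phase tropical hypersurfaces in \cite{KZ,KiNi}. Our theorem says that in the limit no condition on the tropicalization is needed. The idea of realizing absolute Galois groups by compact spaces of multiplicative characters is due to R.~Kucharczyk and P.~Scholze \cite{KuSc}.

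\subsection*{Notations}
Non-Archimedean fields are complete, of residue characteristic zero, and contain a fixed copy of $\Q(i)$. Analytic spaces are Hausdorff. \emph{Smooth} and \emph{\'etale} have the meaning of \cite{Ber93}; in particular a smooth morphism $Y\to X$ is, locally on $Y$, \'etale over some $X\times\Aff^d$. A \emph{manifold} is a Hausdorff locally Euclidean space. Ours are second countable as soon as $X$ is $\sigma$-compact. The cohomology of a topological space is sheaf cohomology. It turns cofiltered limits of compact spaces into colimits, and so does the category of finite covering spaces.

\subsubsection*{Results from geometric topology}
A compact metric space is \emph{cell-like} if it has the shape of a point. A non-empty compact subset of $\R^2$ with zero reduced cohomology is cell-like. A map is \emph{cell-like} if it is proper and surjective with cell-like fibres. We use four classical facts.

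\begin{itemize}
\item[(T1)] A continuous surjection $S^2\to S^2$ with connected fibres is a uniform limit of homeomorphisms \cite{You}. The inverse limit of a sequence of such maps is therefore homeomorphic to $S^2$ \cite{Bro}.
\item[(T2)] Let $p:Z\to W$ be an open map of compact metric spaces, with $W$ finite dimensional and all fibres homeomorphic to $S^2$. Assume that every neighbourhood $O$ of a point $z\in Z$ contains a neighbourhood $N$ of $z$ such that, for all $w$, any two points of $N\cap p^{-1}(w)$ are joined by a path in $O\cap p^{-1}(w)$. Then $p$ is locally trivial \cite{HD}.
\item[(T3)] A map to a manifold $W$ is a \emph{submersion with fibre $\R^m$} if, locally on its source, it is a projection $W'\times\R^m\to W'$ with $W'$ open in $W$. A proper submersion is locally trivial \cite[6.14]{Sie2}, \cite[Essay II, \S1]{KS}.
\item[(T4)] A cell-like map between finite dimensional compact metric spaces is a shape equivalence \cite{Sher}. If there is a cell-like map between two second countable $m$-manifolds and $m\neq3$, they are homeomorphic (\cite{Sie1}, and \cite{Quinn} for $m=4$).
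\end{itemize}

\subsubsection*{Real oriented blow-ups}
Let $\kappa\subset\C$ be algebraically closed, $Y$ a smooth proper $\kappa$-variety, $D=\bigcup_{j\in I}D_j$ a strict normal crossings divisor, and $U=Y\setminus D$. For $y\in Y(\C)$, let $M_y$ be the group of rational functions generated by $\OO_{Y,y}^\times$ and the local equations of the $D_j$. The space $Y^{\log}$ of \cite{KN} consists of the pairs $(y,h)$, where $h:M_y\to S^1$ is a homomorphism with $h(u)=[u(y)]$ for $u\in\OO_{Y,y}^\times$. It is a compact smooth manifold with corners, with interior $U(\C)$.

\section{Phases}

\begin{defi}\label{defphase}
A \emph{phase} on a $\Q(i)$-algebra $A$ is a multiplicative map $\psi:A\to\C$ such that $\psi(z)=[z]$ for $z\in\Q(i)$ and $\psi(a+b)\in\psi(a)\boxplus\psi(b)$ for $a,b\in A$. On a non-Archimedean field we also require that $|\psi|$ be the given norm.
\end{defi}

We call \emph{sector} a non-zero closed convex cone in $\C$ which contains no line. A ray is a sector. The definition of $\boxplus$ gives, for every sector $\Gamma$,
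\begin{equation}\label{sector}
\psi(a),\psi(b)\in\Gamma\quad\Longrightarrow\quad\psi(a+b)\in\Gamma .
\end{equation}
Moreover $\psi(a+b)=\psi(a)$ if $|\psi(b)|<|\psi(a)|$, and the graph of $\boxplus$ is closed in $\C^3$. Hence a phase on $A$ extends uniquely to the completed residue field of the seminorm $|\psi|$.

\begin{lemme}\label{place}
Let $\psi$ be a phase on a field $L$.
\begin{enumerate}
\item Let $a\in L$. Either $\psi(a-z)$ is independent of $z\in\Q(i)$, and we set $\st(a)=\infty$; or there is a unique $p\in\C$ with $\psi(a-z)=[p-z]$ for all $z\in\Q(i)\setminus\{p\}$, and we set $\st(a)=p$.
\item The set $\OO_\psi=\{\st\neq\infty\}$ is a valuation ring of $L$ on which $|\psi|\leq1$. The map $\st:\OO_\psi\to\C$ is a homomorphism whose kernel is the maximal ideal, and $\psi(u)=[\st(u)]$ for $u\in\OO_\psi^\times$.
\item Conversely, let $\OO\supset\Q(i)$ be a valuation ring of $L$ and $s:\OO\to\C$ a $\Q(i)$-algebra homomorphism which kills the maximal ideal. A homomorphism $\psi':L^\times\to\C^\times$ with $|\psi'|\leq1$ on $\OO$ and $\psi'=[s]$ on $\OO^\times$ is a phase, with $\OO_{\psi'}=\OO$ and $\st=s$.
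\item For $f$ in a $\Q(i)$-algebra $A$, the point $\st(f)\in\PP^1(\C)$ depends continuously on the phase on $A$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) This is clear if $|\psi(a)|>1$, or if $|\psi(a-z)|<1$ for some $z$. Otherwise $u(z)=\psi(a-z)$ has modulus one for all $z\in\Q(i)$. Consider the ray $z+\R_{\geq0}u(z)$ and the line $\ell_z$ which contains it. We have $[z'-z]\in u(z)\boxplus-u(z')$. So \emph{the rays of $z$ and $z'$ meet whenever $u(z)\neq u(z')$}. Assume that $u$ is not constant.

Suppose that two of the lines are distinct and parallel. A ray starting strictly between them cannot meet both, so it is parallel to them. Rays on distinct parallel lines do not meet, so $u$ has a constant value $u_0$ in this strip. A ray with direction different from $u_0$ would then meet all the rays starting in the strip, which is impossible. Hence distinct lines are never parallel.

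Three of the lines cannot bound a triangle, since a ray starting inside meets at most two of them. So all the lines pass through one point $p$. The ray of $z\neq p$ meets the ray of any point outside $\ell_z$, and this can only happen at $p$. Thus $u(z)=[p-z]$.

(2) Let $\st(a)=p$ and $\st(b)=q$ be finite, and let $z\neq p+q$. Write $z=z_1+z_2$ in $\Q(i)$, with $p-z_1$ and $q-z_2$ arbitrarily close to $(p+q-z)/2$. Then $\psi(a+b-z)\in[p-z_1]\boxplus[q-z_2]$, so $\psi(a+b-z)=[p+q-z]$. Hence $\st$ is additive, and it is clearly $\Q(i)$-linear. Since $\psi(a^2-z^2)=[p^2-z^2]$ for $z\neq\pm p$, and the $z^2$ are dense in $\C$, we have $\st(a^2)=p^2$. So $\OO_\psi$ is a ring and $\st$ is a homomorphism.

If $\st(a)=\infty$, then $\psi(a^{-1}-z^{-1})=\psi(z-a)/\psi(az)=[-z^{-1}]$, so $\st(a^{-1})=0$. Hence $\OO_\psi$ is a valuation ring with maximal ideal $\ker(\st)$. The other assertions follow from (1).

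(3) By homogeneity it suffices to check that $\psi'(1+b)\in1\boxplus\psi'(b)$ for $b\in\OO$. If $s(b)=0$, then $\psi'(1+b)=1$ and $|\psi'(b)|\leq1$. If $s(b)=-1$, the right-hand side is the unit disc. Otherwise the condition reads $[1+s(b)]\in1\boxplus[s(b)]$, which holds. The last claim follows from (1).

(4) We check that the graph is closed. Let $\psi_\alpha\to\psi$ and $p_\alpha=\st_{\psi_\alpha}(f)\to p$. If $p\neq\infty$ and $z\neq p$, then $\psi(f-z)=\lim[p_\alpha-z]=[p-z]$. If $p=\infty$, then $\psi(f-z)=\lim\psi_\alpha(f)[1-z/p_\alpha]=\psi(f)$.
\end{proof}

By (3) and the divisibility of $S^1$, every $\Q(i)$-embedding $\tilde k\to\C$ comes from a standard phase on $k$.

\begin{lemme}\label{galois}
Let $\psi$ be a phase on a non-Archimedean field $L$, and let $L'/L$ be a finite Galois extension with group $G$. Then $G$ acts simply transitively on the extensions of $\psi$ to $L'$.
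\end{lemme}

\begin{proof}
We count the extensions with lemma \ref{place}. Choose a valuation ring $\OO'$ of $L'$ above $\OO_\psi$, with ramification index $e$ and residue degree $f$. There are $f$ ways to extend $\st$ to $\OO'$. Each of them prescribes $\psi'$ on $L^\times\OO'^\times$, and there remain $e$ ways to extend $\psi'$ to $L'^\times$. The modulus $|\psi'|$ is monotone on the value group of $\OO'$, because it is so on a subgroup of finite index. Hence $\psi'$ is a phase, and $|\psi'|$ is the unique extension of the norm. In residue characteristic zero there is no defect, so we have found $\sum ef=|G|$ extensions.

Let $g\in G$ fix one of them. Then $g$ belongs to the inertia group of $\OO'$. For $a\in L'^\times$ the number $\st(ga/a)$ is a root of unity, and it has argument $\psi'(ga/a)=1$. So $g$ belongs to the wild inertia group, which is trivial. (See \cite[3.3, 5.3]{EP} for these facts.)
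\end{proof}

Let $X$ be an analytic space over a non-Archimedean field $k$. We denote by $X(\T)$ the set of pairs $(x,\psi)$, where $x\in X$ and $\psi$ is a phase on $\Hh(x)$, and by $\tau:X(\T)\to X$ the projection.

If $X=\M(\A)$ is affinoid, $X(\T)$ is the set of phases on $\A$ whose modulus lies in $\M(\A)$. It is a closed subset of a product of closed discs, hence a compact space. If $V\subset X$ is an affinoid domain, the continuous bijection $V(\T)\to\tau^{-1}(V)$ is a homeomorphism. For general $X$, we declare a subset to be closed if its trace on $V(\T)$ is closed for every affinoid domain $V$. Every point of $X$ has a neighbourhood which is a finite union of affinoid domains. So $X(\T)$ is Hausdorff and locally compact, $\tau$ is proper, and morphisms induce continuous maps. If $k$ is separable, $V(\T)$ is metrizable, and so is every compact subset of $X(\T)$.

\begin{defi}
For a phase $\varphi$ on $k$, the space $X^\varphi$ is the fibre of $X(\T)\to\M(k)(\T)$ above $\varphi$.
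\end{defi}

\begin{lemme}\label{etale}
\begin{enumerate}
\item If $U\to X$ is \'etale (resp. finite \'etale), then $U(\T)\to X(\T)$ is a local homeomorphism (resp. a finite covering). Its fibre above $(x,\psi)$ is identified, by any extension of $\psi$ to $\Hh(x)^a$, with the set of $\Hh(x)^a$-points of $U$ above $x$. Its formation commutes with base change.
\item Let $\varphi'$ be an extension of $\varphi$ to $\widehat{k^a}$. Then $(X\widehat\otimes_k\widehat{k^a})^{\varphi'}\to X^\varphi$ is a homeomorphism.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) The description of the fibres is lemma \ref{galois}. If $U$ is a torsor under a finite group $G$, then $G$ acts freely on $U(\T)$, and $U(\T)/G\to X(\T)$ is a proper continuous bijection. So $U(\T)\to X(\T)$ is a covering. A finite \'etale cover is locally associated with such a torsor, and an \'etale morphism is locally finite \'etale. Finally, a map between two local homeomorphisms which is bijective on fibres is an isomorphism; this gives base change.

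(2) Let $k'/k$ be finite Galois. The points of $X_{k'}(\T)$ above a point of $X^\varphi$ form a torsor under the Galois group, which maps equivariantly to the torsor of extensions of $\varphi$. So exactly one of them induces $\varphi'$. Passing to the limit over $k'$, the map of the statement is bijective. It is also continuous and proper.
\end{proof}

\section{The case of the line}

In this section $K$ is an algebraically closed, non-trivially valued non-Archimedean field, and $\varphi$ is \emph{any} phase on $K$. This generality is needed because $K$ will be the completed algebraic closure of some $\Hh(x)$. We set $E=(\Aff^{1,an}_K)^\varphi$. A point $y\in E$ is a phase on $K[T]$, so it is determined by the numbers $y(T-a)$ for $a\in K$, and these define the topology. Evaluation gives a continuous injection $K\to E$. The set $\varphi(K)$ is dense in $\C$.

\begin{lemme}\label{dense}
\begin{enumerate}
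\item If $y\neq y'$, there is $a\in K$ such that $y(T-a)$ and $y'(T-a)$ are non-zero and have different arguments. The same then holds for all $a'$ close to $a$.
\item The set $K$ is dense in $E$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) Choose $a$ such that $c=y(T-a)$ and $c'=y'(T-a)$ differ. If $|c|=|c'|$ we are done. If $|c'|<|c|$, choose $b$ with $|c'|<|b|<|c|$ and $[\varphi(-b)]\neq[c]$. At $a+b$ the two values are $c$ and $\varphi(-b)$. A small change of $a$ does not change non-zero values.

(2) Let $y\notin K$, so that $y$ is a phase on $K(T)$, and let $A\subset K$ be finite and non-empty. We look for $t\in K$ with $\varphi(t-a)$ close to $y(T-a)$ for $a\in A$. After a translation, $0\in A$ and $T/(T-a)\in\OO_y$ for all $a\in A$.

Assume first that $p=\st(T/e)\in\C^\times$ for some $e\in K^\times$. Take $t=e\zeta$, with $\zeta\in\Q(i)$ close to $p$. If $\st(a/e)=\infty$, both values equal $\varphi(-a)$. Otherwise $\st(a/e)\neq p$, by our normalization. The two values are then $\varphi(e)[\zeta-\st(a/e)]$ and $\varphi(e)[p-\st(a/e)]$.

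If there is no such $e$, every $a\in A$ is either \emph{small}, with $\st(a/T)=0$ and $y(T-a)=y(T)$, or \emph{large}, with $\st(T/a)=0$ and $y(T-a)=\varphi(-a)$. It suffices to find $t$ such that $\varphi(t)$ is close to $y(T)$, and such that $\st(a/t)$ for small $a$ and $\st(t/a)$ for large $a$ are close to $0$. We take $t=e\zeta$ with $\zeta\in\Q(i)$ of suitable argument, and choose $e$ and $|\zeta|$ as follows. If a small $a$ has $|a|=|y(T)|$, then $e$ is the biggest small element for the valuation of $\OO_\varphi$, and $|\zeta|$ is big. Failing this, if a large $a$ has $|a|=|y(T)|$, then $e$ is the least large element and $|\zeta|$ is small. In the remaining case, any $e$ with $|e|$ close enough to $|y(T)|$ works.
\end{proof}

\begin{defi}
For $a\in K$ and a sector $\Gamma$, let $V(a,\Gamma)=\{y\in E: y(T-a)\in\Gamma\}$. A subset of $E$ is \emph{convex} if it is compact and is an intersection of sets $V(a,\Gamma)$.
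\end{defi}

\begin{rem}\label{examples}
Let $p\in\C$ and $c\in\C^\times$. By lemma \ref{place}, the set $\{\st(T)=p\}$ is the intersection of the $V(z,\R_{\geq0}(p-z))$ for $z\in\Q(i)\setminus\{p\}$. The set $\{y(T)=c\}$ is the intersection of the $V(b,\R_{\geq0}c)$ for $|b|<|c|$ and of the $V(b,\R_{\geq0}\varphi(-b))$ for $|b|>|c|$. Hence the sets
\[
\{\st(T)=p\}\qquad\text{and}\qquad\{\st(T)=0,\ y(T)=c\},\quad 0<|c|\leq1,
\]
are convex. They are non-empty by compactness. For the first, let $\zeta\in\Q(i)$ tend to $p$. For the second, let $\varphi(t)$ tend to $c$ if $|c|<1$, and let $\zeta\to0$ with $[\zeta]\to c$ if $|c|=1$.
\end{rem}

The next lemma is an intermediate value theorem.

\begin{lemme}\label{ivt}
Let $C\subset V(a,\Gamma)$ be convex. Let $y,y'\in C$ be such that $y(T-a)$ and $y'(T-a)$ are non-zero, and let $R\subset\Gamma$ be a ray lying strictly between these two values. Then $C$ meets $V(a,R)$.
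\end{lemme}

\begin{proof}
Fix finitely many sets $V(b_j,\Gamma_j)$ containing $C$. Choose $t,t'\in K$ close to $y,y'$, with $t=y$ if $y\in K$ and $t'=y'$ if $y'\in K$. Then $\varphi(t-b_j)$ and $\varphi(t'-b_j)$ lie in an arbitrarily small enlargement of $\Gamma_j$, and $R$ lies strictly between $\varphi(t-a)$ and $\varphi(t'-a)$.

Let $\omega=[\varphi(t'-a)/\varphi(t-a)]$. There is $r>0$ with $\varphi(t-a)(1+r\omega)\in R$. Take $\zeta\in\Q(i)$ close to $r\omega$, and set
\[
\lambda=\zeta\,\frac{t-a}{t'-a},\qquad s=\frac{t+\lambda t'}{1+\lambda}.
\]
Then $[\varphi(\lambda)]$ is close to $1$. Hence so is $[\varphi(1+\lambda)]$, and $|1+\lambda|=\max(1,|\lambda|)$. We have
\[
s-a=\frac{(t-a)(1+\zeta)}{1+\lambda},\qquad s-b_j=\frac{(t-b_j)+\lambda(t'-b_j)}{1+\lambda}.
\]
So $\varphi(s-a)$ lies in a small enlargement of $R$ and, by \eqref{sector}, $\varphi(s-b_j)$ lies in a small enlargement of $\Gamma_j$. Since $|s-a|\leq|t-a|$, the points $s$ stay in a compact subset of $E$. As the finite family grows and the enlargements shrink, they have a cluster point, which belongs to $C\cap V(a,R)$.
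\end{proof}

\begin{prop}\label{acyclic}
A non-empty convex set $C$ satisfies $\widetilde H^q(C,\Z)=0$ for all $q$. In particular it is connected.
\end{prop}

\begin{proof}
We cut a minimal counterexample, as is usual in topological convexity \cite{vdV}. Let $q\geq0$ be the least degree in which some non-empty convex set $C$ carries a reduced class $\alpha\neq0$. By continuity of cohomology and Zorn's lemma, we may assume that $\alpha$ vanishes on every smaller non-empty convex set. The set $C$ has two distinct points $y,y'$. Take $a$ as in lemma \ref{dense}~(1).

Assume that $a\in C$. Cover $\C$ by finitely many sectors $\Gamma_j$, none of which contains both $y(T-a)$ and $y'(T-a)$. The convex sets $C_j=C\cap V(a,\Gamma_j)$ cover $C$ and are smaller than $C$. All their intersections contain $a$, so they have no reduced cohomology in degrees $<q$. By Mayer--Vietoris, $\widetilde H^q(C)\to\bigoplus\widetilde H^q(C_j)$ is injective. This is a contradiction.

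Assume that $a\notin C$. Then $C\subset V(b,\Gamma')$ for some $b,\Gamma'$ with $\varphi(a-b)\notin\Gamma'$. The cone $\Gamma=\Gamma'+\R_{\geq0}\varphi(b-a)$ is therefore a sector, and $C\subset V(a,\Gamma)$ by \eqref{sector}. Cut $\Gamma$ along a ray lying strictly between $y(T-a)$ and $y'(T-a)$. This writes $C$ as a union of two smaller convex sets, whose intersection is non-empty by lemma \ref{ivt}. We conclude in the same way.
\end{proof}

\begin{prop}\label{sphere}
If $K$ is separable, $P=(\PP^{1,an}_K)^\varphi$ is homeomorphic to $S^2$.
\end{prop}

\begin{proof}
We call \emph{node} a set $\nu=a+e\OO_\varphi$ with $a\in K$ and $e\in K^\times$, and we fix such a pair $(a,e)$ for each node. Two nodes are nested or disjoint, and there is a smallest node containing both, their \emph{join}. Let $\D=\C\cup\infty\cdot S^1$ be the closed disc which compactifies $\C$. With $T_\nu=(T-a)/e$, define
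\[
c_\nu:E\to\D,\qquad
c_\nu(y)=\begin{cases}\st(T_\nu)&\text{if } \st(T_\nu)\neq\infty,\\ \infty\cdot[y(T_\nu)]&\text{otherwise.}\end{cases}
\]
This map is continuous by lemma \ref{place}. Another choice of $(a,e)$ changes it by an affine automorphism of $\D$.

Let $\mathcal N$ be a non-empty finite set of nodes, stable under joins. It is a rooted tree, with root $\nu_0$. To a child $\nu'=a'+e'\OO_\varphi$ of $\nu$ we attach the point $p_{\nu'}=c_\nu(a')\in\C$. Distinct children of $\nu$ give distinct points, since otherwise their join would be strictly smaller than $\nu$. By lemma \ref{place}, if $c_\nu(y)\neq p_{\nu'}$, then $c_{\nu'}(y)$ is the point of $\partial\D$ given by the direction from $p_{\nu'}$ to $c_\nu(y)$, multiplied by $[\varphi(e/e')]$.

These relations define a subset $\Delta_{\mathcal N}\subset\D^{\mathcal N}$, which has the following description. Take one copy of $\D$ for each node. In the copy of $\nu$, replace each $p_{\nu'}$ by its circle of directions, and glue the copy of $\nu'$ along this circle. Thus $\Delta_{\mathcal N}$ is a closed disc. Let $\Sigma_{\mathcal N}\simeq S^2$ be obtained by collapsing its boundary $\{c_{\nu_0}\in\partial\D\}$ to a point. Sending $\infty$ to that point, we get a continuous map
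\[
c_{\mathcal N}:P\to\Sigma_{\mathcal N}.
\]
It is surjective, because the points $a+e\zeta$, for $\zeta\in\Q(i)$ and $a+e\OO_\varphi\in\mathcal N$, have dense image.

The fibres of $c_{\mathcal N}$ are connected. Indeed, each fibre of $c_\nu$ is an intersection of sets $V(b,\Gamma)$. This is remark \ref{examples} for finite values, and $c_\nu(y)=\infty\cdot u$ means that $y(T_\nu-z)\in\R_{\geq0}u$ for all $z\in\Q(i)$. So the fibres are convex, except the one above the collapsed point. That one is $\{\st(1/T_{\nu_0})=0\}$, which is convex in the coordinate $1/T_{\nu_0}$. Proposition \ref{acyclic} applies in both cases.

Let $K_0$ be a countable dense subfield of $K$. Exhaust the nodes $a+e\OO_\varphi$ with $a,e\in K_0$ by an increasing sequence of trees $\mathcal N_m$. The maps $c_{\mathcal N_m}$ separate the points of $P$. To see this, take $a\in K_0$ as in lemma \ref{dense}~(1) and $|e|$ small, and note that a given point of $E$ is not collapsed once the root is large. Hence $P=\varprojlim\Sigma_{\mathcal N_m}$. The transition maps are surjective, and their fibres are images of connected sets. We conclude with (T1).
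\end{proof}

\section{Global results}

In this section $k$ is separable and non-trivially valued.

\subsection{The smooth case}
Let $X$ be a good $k$-analytic space and $W\to X(\T)$ a continuous map. For a morphism $Y\to X$ we write $Y_W=W\times_{X(\T)}Y(\T)$.

\begin{lemme}\label{bundle}
If $W$ is a finite dimensional compact metric space, then $Z=(X\times\PP^1)_W\to W$ is locally trivial with fibre $S^2$.
\end{lemme}

\begin{proof}
The space $Z$ is compact and metrizable. Let $w\in W$ have image $(x,\psi)$, and extend $\psi$ to the separable field $K=\widehat{\Hh(x)^a}$. By lemma \ref{etale}~(2) and proposition \ref{sphere}, the fibre $Z_w=(\PP^{1,an}_K)^\psi$ is a sphere. We check the other hypotheses of (T2) at a point $z\in Z_w$. Replacing $T$ by $1/T$ if necessary, we assume $z\neq\infty$.

Let $a$ be a function on an \'etale neighbourhood of the geometric point $\M(K)\to X$. By lemma \ref{etale}~(1), it defines above a neighbourhood of $w$ a continuous section $T=a$, and a continuous function $z'\mapsto z'(T-a)$ away from $\infty$. Since $X$ is good, the values of these functions form a dense subset of $K$.

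Consider the sets
\[
N=\{z'\in Z \text{ above } W' : z'\neq\infty,\ z'(T-a_j)\in\Gamma_j \text{ for } j=1,\dots,m\}.
\]
Here the $a_j$ are such functions, $\Gamma_j$ is a sector whose interior contains $z(T-a_j)$, and $W'$ is a small compact neighbourhood of $w$. We always include among the $a_j$ two constants $\pm b\in k$ with $|b|>|z(T)|$, with two sectors which meet only at $0$. This forces $|T|\leq|b|$ on $N$. So $N$ is a compact neighbourhood of $z$. These sets form a filtered family, whose intersection is $\{z\}$ by lemma \ref{dense}~(1). Hence they form a basis of neighbourhoods of $z$.

Let $O$ be an open neighbourhood of $z$, and choose $N\subset O$. Every fibre $N_{w'}$ is convex, hence connected or empty. So it lies in a single component of the open subset $O_{w'}$ of a sphere, and this component is path connected.

It remains to prove openness. By lemma \ref{dense}~(2), $O_w$ contains a point of $K$, which we may take to be the value of a function $a$ as above. The section $T=a$ stays in $O$ near $w$. So the image of $O$ is a neighbourhood of $w$.
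\end{proof}

\begin{prop}\label{affine}
If $W\simeq\R^m$, then $(X\times\Aff^d)_W$ is homeomorphic to $W\times\R^{2d}$ over $W$. In particular $(\Aff^{n,an}_k)^\varphi\simeq\R^{2n}$ for every phase $\varphi$ on $k$.
\end{prop}

\begin{proof}
Let $d=1$. By lemma \ref{bundle}, $(X\times\PP^1)_W$ is an $S^2$-bundle with a continuous section $\infty$. Using local sections of $SO(3)\to S^2$, we find local trivializations in which this section is constant. Its complement is then an $\R^2$-bundle over $\R^m$, hence a trivial one. The general case follows by induction, on replacing $X$ by $X\times\Aff^{d-1}$ and $W$ by $(X\times\Aff^{d-1})_W$.
\end{proof}

\begin{theo}\label{ehresmann}
Let $X$ be good, $Y\to X$ smooth of pure relative dimension $d$, and $W\to X(\T)$ a continuous map from a manifold. Then $Y_W\to W$ is a submersion with fibre $\R^{2d}$. If $Y\to X$ is also proper, $Y_W\to W$ is locally trivial and its fibres are closed $2d$-manifolds.
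\end{theo}

\begin{proof}
We may assume $W\simeq\R^m$. Locally $Y$ is \'etale over $X\times\Aff^d$, so the first assertion follows from lemma \ref{etale} and proposition \ref{affine}. If $Y\to X$ is proper, so is $Y_W\to W$, because $\tau$ is proper. We then apply (T3).
\end{proof}

\subsection{The algebraic case}\label{algebraic}
We now assume in addition that $k$ is algebraically closed and that $\varphi$ is standard. We choose a coefficient field $\kappa\subset k^\circ$, so that $\kappa\simeq\tilde k$, and we view $\kappa$ as a subfield of $\C$ through $\iota$. Then $\st$ is the identity on $\kappa$.

Let $(Y,D)$ and $U$ be as in the notations, of pure dimension $n$. We set
\[
\widehat Y=\{(y,h,\rho)\in Y^{\log}\times(0,1]^I : \rho_j=1 \text{ whenever } y\notin D_j\}.
\]
This is $Y^{\log}$ with an open collar attached outside each face. Choosing compatible collars of the faces inside $Y^{\log}$, one sees that $\widehat Y$ is homeomorphic to the interior $U(\C)$.

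Let $(x,\psi)\in(U_k^{an})^\varphi$. By the valuative criterion of properness, $x$ extends to an $\OO_\psi$-point of $Y$. Applying $\st$, we get its \emph{centre} $y\in Y(\C)$. Let $h$ be the restriction of $[\psi]$ to $M_y$, and let $\rho_j$ be the modulus at $x$ of a local equation of $D_j$ at $y$. This defines a map
\[
q:(U_k^{an})^\varphi\to\widehat Y .
\]
The centre lies in an affine open subset with coordinates $f_1,\dots,f_m$ exactly when $x$ does and all the $\st(f_l)$ are finite, and it is then $(\st(f_l))_l$. So $q$ is continuous by lemma \ref{place}~(4). It is proper, because the inequalities $\rho_j\geq\varepsilon$ define a compact subset of $U_k^{an}$.

\begin{prop}\label{celllike}
The map $q$ is cell-like. Consequently $(U_k^{an})^\varphi$ is homeomorphic to $U(\C)$ for every smooth separated $\kappa$-variety $U$.
\end{prop}

\begin{proof}
Fix $(y,h,\rho)\in\widehat Y$. Choose \'etale coordinates $z_1,\dots,z_n$ near $y$ such that $z_1,\dots,z_r$ define the components $D_1,\dots,D_r$ passing through $y$. They send $q^{-1}(y,h,\rho)$ to the set $F\subset(\Aff^{n,an}_k)^\varphi$ given by
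\[
\st(T_j)=z_j(y)\quad(j\leq n),\qquad\psi(T_j)=\rho_jh(z_j)\quad(j\leq r).
\]
This map is bijective. Indeed, let $(x,\psi)\in F$ and extend $\psi$ to $K=\Hh(x)^a$. By lemma \ref{etale}, the points above $(x,\psi)$ are the $K$-points of the \'etale chart above $x$. The valuation ring of $\psi$ in $K$ is strictly henselian, so exactly one of these points is integral and reduces to $y$. By compactness, $q^{-1}(y,h,\rho)\simeq F$.

Let $F_j\subset(\Aff^{j,an}_k)^\varphi$ be defined by the conditions on $T_1,\dots,T_j$. It is a compact subset of $\R^{2j}$ by proposition \ref{affine}. The fibres of $F_j\to F_{j-1}$ are the non-empty convex sets of remark \ref{examples}. By propositions \ref{acyclic} and \ref{sphere} they are acyclic compact subsets of a plane, so they are cell-like. By (T4), $F=F_n$ has the shape of the point $F_0$.

Thus $q$ is a cell-like map between two $2n$-manifolds, and they are homeomorphic by (T4). By the theorems of Nagata and Hironaka, every smooth separated variety has a compactification $(Y,D)$ as above.
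\end{proof}

\begin{prop}\label{proper}
Let $\X$ be a smooth proper $k$-scheme, and $\sigma:k\to\C$ an embedding which agrees with $\iota$ on $\overline\Q$. Then $(\X^{an})^\varphi$ is homeomorphic to $(\X\otimes_{k,\sigma}\C)(\C)$.
\end{prop}

\begin{proof}
We may assume that $\X$ is connected. It is the fibre, at a point $b\in B(k)$, of a smooth proper family $\Y\to B$ over a smooth connected affine $\overline\Q$-variety. Let $b_0\in B(\overline\Q)$. The manifold $(B_k^{an})^\varphi\simeq B(\C)$ is connected. So theorem \ref{ehresmann}, proposition \ref{celllike} and the classical theorem of Ehresmann give in turn
\[
(\X^{an})^\varphi\simeq(\Y_{b_0,k}^{an})^\varphi\simeq\Y_{b_0}(\C)\simeq\Y_{\sigma(b)}(\C).\qedhere
\]
\end{proof}

\section{From phases to \'etale cohomology}

Here $k$ is algebraically closed and $\varphi$ is a standard phase. Until \ref{statement} we make no other assumption on $k$.

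\subsection{The case of a point}

\begin{prop}\label{point}
Let $K$ be an algebraically closed non-Archimedean extension of $k$, and let $P$ be the compact space of phases on $K$ which extend $\varphi$. Then $P$ is non-empty and connected, its finite covering spaces are trivial, and $H^q(P,\Lambda)=0$ for $q>0$ and $\Lambda$ finite.
\end{prop}

\begin{proof}
By divisibility we can write $|K^\times|=|k^\times|\times Q$ for a $\Q$-vector space $Q$, and lift $Q$ to a subgroup of $K^\times$. A point of $P$ gives a character $Q\to S^1$, and a phase on the trivially valued field $\tilde K$ which extends $[\iota]$. These data determine it, and they can be chosen freely: the condition $\psi(1+b)\in1\boxplus\psi(b)$ for $|b|\leq1$ involves only the residue field. So
\[
P=\tilde P\times\operatorname{Hom}(Q,S^1),
\]
where $\tilde P$ is the corresponding space of phases on $\tilde K$.

Consider the pairs $(Y,D)$ over $\tilde k\subset\C$ as in the notations, where the function field of $Y$ is a subfield of $\tilde K$. By resolution of singularities they form a cofiltered system, with transition maps sending $Y'\setminus D'$ to $Y\setminus D$. The limit of the schemes $U=Y\setminus D$ is $\operatorname{Spec}\tilde K$. Taking centres as in \ref{algebraic} gives a continuous map $\tilde P\to\varprojlim Y^{\log}$.

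This map is bijective. Indeed, for a compatible family $(y,h)$, the union of the rings $\OO_{Y,y}$ is a valuation ring of $\tilde K$, equipped with an evaluation map to $\C$. The maps $h$ glue to a character of $\tilde K^\times$, and lemma \ref{place}~(3) provides the inverse. Therefore
\[
P=\varprojlim\ Y^{\log}\times\operatorname{Hom}(Q',S^1),
\]
where $Q'$ runs over the finitely generated subgroups of $Q$.

Each term of this system is naturally homotopy equivalent to the space of complex points of $U\times\operatorname{Spec}\tilde k[Q']$. We apply Artin's comparison theorem and the Riemann existence theorem. They show that the cohomology with coefficients in $\Lambda$ and the finite covers of $P$ are those of the \'etale site of $\operatorname{Spec}\tilde K[Q]$. This scheme is a limit of tori over an algebraically closed field of characteristic zero. Since $Q$ is divisible, every finite cover and every class of positive degree becomes trivial in the limit.
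\end{proof}

\subsection{The comparison theorem}
Let $X$ be a $k$-analytic space. By lemma \ref{etale}, the functor $U\mapsto U^\varphi$ sends \'etale $X$-spaces to local homeomorphisms over $X^\varphi$, and it preserves finite limits and coverings. It defines a morphism of topoi $\varepsilon:X^\varphi\to X_{\text{\'et}}$. If $\pi:X_{\text{\'et}}\to|X|$ is the projection, then $\pi\varepsilon=\tau$.

\begin{prop}\label{comparison}
\begin{enumerate}
\item For every \'etale sheaf $F$ of $\Z/m\Z$-modules, the natural map $R\pi_*F\to R\tau_*\varepsilon^*F$ is an isomorphism.
\item For $S\subset X$ locally closed and $\Lambda$ finite, $H^q_c((X,S)_{\text{\'et}},\Lambda)\simeq H^q_c(S^\varphi,\Lambda)$.
\item The functor $U\mapsto U^\varphi$ is an equivalence from finite \'etale covers of $X$ to finite covering spaces of $X^\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x\in X$, let $G$ be the absolute Galois group of $\Hh(x)$, and let $P$ be the space of proposition \ref{point} for $K=\widehat{\Hh(x)^a}$. By lemma \ref{galois}, $G$ acts freely on $P$ and $\tau^{-1}(x)=P/G$. Moreover $P$ is the limit of the connected finite Galois coverings $P/H$, for $H$ open and normal in $G$. Proposition \ref{point} then has two consequences. The finite covering spaces of $P/G$ are the finite $G$-sets. By the Cartan--Leray spectral sequence, the sheaf on $P/G$ attached to a discrete torsion $G$-module $M$ has cohomology $H^q(G,M)$.

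(1) The restriction of $\varepsilon^*F$ to $P/G$ is the sheaf attached to the stalk $F_x$. This follows from lemma \ref{etale} for representable sheaves, and by taking colimits in general. Since $\tau$ is proper,
\[
(R^q\tau_*\varepsilon^*F)_x=H^q(G,F_x).
\]
By \cite[4.2.4]{Ber93} we also have $(R^q\pi_*F)_x=H^q(G,F_x)$. It follows that $\pi_*F\to\tau_*\varepsilon^*F$ is an isomorphism, and that $\varepsilon^*F$ is $\tau_*$-acyclic when $F$ is injective. This proves (1).

(2) Replacing $X$ by an open subset, we assume that $S$ is closed. Let $\Lambda_S$ be the direct image on $|X|$ of the constant sheaf on $S$. The left-hand side is $H^q_c(X_{\text{\'et}},\pi^*\Lambda_S)$, and $\varepsilon^*\pi^*\Lambda_S=\Lambda_{S^\varphi}$. We apply $R\Gamma_c(|X|,-)$ to (1).

(3) Both categories form stacks on $|X|$, so it suffices to compare their stalks at $x$. The first stalk is the category of finite $G$-sets, by \cite[3.4.1]{Ber93}. Since $\tau$ is proper, the second is the category of finite covering spaces of $P/G$.
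\end{proof}

\begin{rem}
The $\ell$-adic groups of \cite{Mar} are defined from the coefficients $\Z/\ell^m\Z$ by a projective limit. For a semi-algebraic set $S$ they are therefore computed on $S^\varphi$. By lemma \ref{etale}~(2), if $X$ and $S$ come from a field such as $\C((t))$, the space $S^\varphi$ can be formed without extending scalars.
\end{rem}

\subsection{Statement of the main theorem}\label{statement}
We can now assemble the results.

\begin{theo}\label{main}
Let $k$ be algebraically closed, non-trivially valued, separable and of residue characteristic zero. Let $\varphi$ be a standard phase on $k$, with embedding $\iota$, and let $X$ be a Hausdorff $k$-analytic space.
\begin{enumerate}
\item If $X$ is smooth of pure dimension $n$, then $X^\varphi$ is a topological manifold of dimension $2n$. If moreover $Y\to X$ is smooth and proper, then $Y^\varphi\to X^\varphi$ is a locally trivial fibration.
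\item If $X=\X^{an}$ for a smooth proper $k$-scheme $\X$, then $X^\varphi$ is homeomorphic to $(\X\otimes_{k,\sigma}\C)(\C)$, for every embedding $\sigma:k\to\C$ which agrees with $\iota$ on $\overline\Q$.
\item For every locally closed $S\subset X$ and every finite abelian group $\Lambda$, there are canonical isomorphisms $H^q_c((X,S)_{\text{\'et}},\Lambda)\simeq H^q_c(S^\varphi,\Lambda)$. Finite \'etale covers of $X$ are equivalent to finite covering spaces of $X^\varphi$.
\end{enumerate}
\end{theo}

\begin{proof}
For (1), apply theorem \ref{ehresmann} first to $X\to\M(k)$ with $W=\{\varphi\}$. Then apply it with $W=X^\varphi$ to each part of $Y$ of pure relative dimension. Assertions (2) and (3) are propositions \ref{proper} and \ref{comparison}.
\end{proof}

\begin{rem}
Phases exist only in residue characteristic zero, since $1\boxplus1=\{1\}$ forces $|m|=1$ for all integers $m>0$. Separability is necessary in (1): otherwise $\PP^{1,an}_k$ contains uncountably many disjoint open discs, which is impossible for a quotient of a compact manifold. It is a mild restriction, since a compact analytic space is described by countably many elements of $k$. We do not prove that $S^\varphi$ is triangulable when $S$ is a singular semi-algebraic set.
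\end{rem}

\section{Analogous statements for Milnor fibrations}\label{milnor}

Let $\kappa\subset\C$ be a countable algebraically closed field. For $\eta\in\C$ with $|\eta|=|t|$, the formula
\[
\varphi_\eta(ct^m+\text{higher terms})=[c]\,\eta^m
\]
defines a phase on $\kappa((t))$. These phases form a circle, and their extensions to $k=\widehat{\kappa((t))^a}$ are standard. Taking this circle for $W$ in theorem \ref{ehresmann}, we obtain a geometric monodromy, with no assumption of convergence or algebraicity.

\begin{prop}
Let $X$ be a smooth proper $\kappa((t))$-analytic space of pure dimension $n$. The spaces $X^{\varphi_\eta}$ are the fibres of a locally trivial bundle of closed $2n$-manifolds over the circle.
\end{prop}

We turn to the local situation of \cite{HL}. Let $f\in\kappa[x_1,\dots,x_n]$ be non-constant, with $f(0)=0$. Its analytic Milnor fibre is the $k$-analytic space
\[
\mathcal F=\{x : |x_j|<1 \text{ for all } j,\ f(x)=t\}.
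\]
It is smooth, because the critical values of $f$ lie in $\kappa$. Let $U=\{f\neq0\}\subset\Aff^n_\kappa$. Choose a compactification $(Y,D)$ of $U$ which dominates $\PP^n$, such that the preimage of the origin is a union of components $D_j$, $j\in J$. Let $N_j$ be the order of $f$ along $D_j$, for $j\in I$. We set
\[
A_\eta=\Big\{(y,h,\rho)\in\widehat Y : \rho_j<1\text{ for some } j\in J,\quad h(f)\prod_{j\in I}\rho_j^{N_j}=\eta\Big\}.
\]
This space is obtained from the real oriented blow-up of a resolution by inserting a simplex at each corner. Up to its boundary, it is the model of the Milnor fibre introduced by N.~A'Campo \cite{AC}.

\begin{prop}
Let $\varphi$ be an extension of $\varphi_\eta$ to $k$. Then $\mathcal F^\varphi$ is a manifold of dimension $2n-2$, homeomorphic to $A_\eta$.
\end{prop}

\begin{proof}
A point of $U_k^{an}$ lies in the open unit polydisc if and only if $\rho_j<1$ for some $j\in J$. Moreover $\psi(f)=h(f)\prod\rho_j^{N_j}$. So $q$ restricts to a proper map $q_{\mathcal F}:\mathcal F^\varphi\to A_\eta$.

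Fix a point $(y,h,\rho)\in A_\eta$, and number the components so that $1\in J$ and $\rho_1<1$. Then $y\in D_1$ and $N_1>0$. On an \'etale neighbourhood of $y$, which by henselianity does not change the set of points with centre $y$, we can choose the coordinates so that $f=z_1^{N_1}\cdots z_r^{N_r}$. Near our point, $\rho_1$ and $h(z_1)$ belong to a system of coordinates on $\widehat Y$, and the equation of $A_\eta$ can be solved for them. So $A_\eta$ is a manifold of dimension $2n-2$.

As in the proof of proposition \ref{celllike}, the fibre of $q_{\mathcal F}$ is the subset of $F$ given by the equation $T_1^{N_1}\cdots T_r^{N_r}=t$. Forgetting $T_1$ maps it bijectively to the set defined in $(\Aff^{n-1,an}_k)^\varphi$ by the conditions on $T_2,\dots,T_n$. Indeed, above a point of that set, the $N_1$ solutions $T_1$ have as phases the $N_1$ distinct roots of $(\rho_1h(z_1))^{N_1}$. By lemma \ref{etale}, exactly one point has $\psi(T_1)=\rho_1h(z_1)$, and it has $\st(T_1)=0$ since $\rho_1<1$.

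The proof of proposition \ref{celllike} shows that this set is cell-like. So $q_{\mathcal F}$ is a cell-like map between manifolds of dimension $2n-2$, and (T4) applies.
\end{proof}

\begin{thebibliography}{AHLS26}

\bibitem[A'C75]{AC} N.~A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).

\bibitem[AHLS26]{AHLS} P.~Achinger, K.~H\"ubner, M.~Lara, J.~Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601.

\bibitem[AT21]{AT} P.~Achinger, M.~Talpo, \emph{Betti realization of varieties defined by formal Laurent series}, Geom. Topol. 25 (2021).

\bibitem[Ayo10]{Ay} J.~Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Ber15]{Ber15} V.~Berkovich, \emph{Complex analytic vanishing cycles for formal schemes}, preprint.

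\bibitem[Bro60]{Bro} M.~Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem[CVY26]{CVY} P.~Cubides Kovacsics, M.~Vicar\'ia, J.~Ye, \emph{Analytification and tropicalization via hyperfields and definable types}, arXiv:2610.30762.

\bibitem[EP05]{EP} A.~Engler, A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[HD58]{HD} M.-E.~Hamstrom, E.~Dyer, \emph{Regular mappings and the space of homeomorphisms on a 2-manifold}, Duke Math. J. 25 (1958), 521--531.

\bibitem[HL15]{HL} E.~Hrushovski, F.~Loeser, \emph{Monodromy and the Lefschetz fixed point formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[JSY22]{JSY} P.~Jell, C.~Scheiderer, J.~Yu, \emph{Real tropicalization and analytification of semialgebraic sets}, Int. Math. Res. Not. (2022).

\bibitem[Jun21]{Jun} J.~Jun, \emph{Geometry of hyperfields}, J. Algebra 569 (2021).

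\bibitem[KN99]{KN} K.~Kato, C.~Nakayama, \emph{Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\C$}, Kodai Math. J. 22 (1999).

\bibitem[KZ18]{KZ} G.~Kerr, I.~Zharkov, \emph{Phase tropical hypersurfaces}, Geom. Topol. 22 (2018).

\bibitem[KN21]{KiNi} Y.~R.~Kim, M.~Nisse, \emph{A natural topological manifold structure of phase tropical hypersurfaces}, J. Korean Math. Soc. 58 (2021).

\bibitem[KS77]{KS} R.~Kirby, L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem[KS18]{KuSc} R.~Kucharczyk, P.~Scholze, \emph{Topological realisations of absolute Galois groups}, in Cohomology of arithmetic groups, Springer, 2018.

\bibitem[Mar12]{Mar} F.~Martin, \emph{Cohomology of locally-closed semi-algebraic subsets}, arXiv:1210.4521.

\bibitem[Mik04]{Mik} G.~Mikhalkin, \emph{Decomposition into pairs-of-pants for complex algebraic hypersurfaces}, Topology 43 (2004).

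\bibitem[Pay09]{Payne} S.~Payne, \emph{Analytification is the limit of all tropicalizations}, Math. Res. Lett. 16 (2009).

\bibitem[Qui82]{Quinn} F.~Quinn, \emph{Ends of maps III: dimensions 4 and 5}, J. Differential Geom. 17 (1982).

\bibitem[She72]{Sher} R.~B.~Sher, \emph{Realizing cell-like maps in Euclidean space}, General Topology Appl. 2 (1972).

\bibitem[Sie72a]{Sie1} L.~Siebenmann, \emph{Approximating cellular maps by homeomorphisms}, Topology 11 (1972).

\bibitem[Sie72b]{Sie2} L.~Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).

\bibitem[vdV93]{vdV} M.~van de Vel, \emph{Theory of convex structures}, North-Holland, 1993.

\bibitem[Vir11]{Viro} O.~Viro, \emph{On basic concepts of tropical geometry}, Proc. Steklov Inst. Math. 273 (2011).

\bibitem[You48]{You} J.~W.~T.~Youngs, \emph{Homeomorphic approximations to monotone mappings}, Duke Math. J. 15 (1948).

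\end{thebibliography}

\end{document}
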